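\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\las}{\operatorname{las}_2}
\newcommand{\tr}{\operatorname{trace}}

\title[Forbidding one intersection]{Forbidding one intersection:\\
semidefinite programming and exact bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\mathcal F$ and $\mathcal G$ be families of subsets of an $n$-element set such that
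$|F\cap G|\neq\ell$ for all $F\in\mathcal F$ and $G\in\mathcal G$. We show that the second
level of the Lasserre hierarchy proves the exponential bound of Frankl and R\"odl for
uniform families of this kind, and also for binary codes with a forbidden distance
$(1-\gamma)n$. For codes it gives the optimal exponent whenever $n^{-1/2}\ll\gamma\ll1$.
This answers a question of Kauers, O'Donnell, Tan, and Zhou. The same idea leads to exact
results when $\ell$ is at most a small constant times $n$. If the sets have linear size,
then $\mathcal F$ and $\mathcal G$ can be replaced with cross $(\ell+1)$-intersecting
families without any loss of product measure. In the same range we solve Erd\H{o}s's
forbidden intersection problem, with the extremal configurations.
\end{abstract}
\maketitle

\section{Introduction}
Let $n$ and $\ell$ be positive integers. Throughout the paper we put $t=\ell+1$ and
$[n]=\{1,\ldots,n\}$. Two families $\FF,\GG\subset2^{[n]}$ are cross $t$-intersecting if
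$|F\cap G|\geq t$ whenever $F\in\FF$ and $G\in\GG$. They are cross $\ell$-avoiding if we only
require $|F\cap G|\neq\ell$. A single family is $t$-intersecting if it is cross
$t$-intersecting with itself, and $\ell$-avoiding if no two distinct members share exactly
$\ell$ elements.

For $t$-intersecting families there are exact theorems, due to Katona \cite{Katona},
Wilson \cite{W}, and Ahlswede and Khachatrian \cite{AK1997}. There is also an algebraic
method. Wilson's proof can be read as a solution to a semidefinite programming (SDP)
problem, and this approach was carried over to pairs of families by Suda and Tanaka
\cite{ST} and by Tanaka and Tokushige \cite{TT}. In this paper we ask how much of this
survives when only one intersection size is forbidden. The basic result in that situation
is the following.

\begin{thm}[\cite{FR}]\label{thm:FR}
For every $\epsilon>0$ there is $c>0$ with the following property. Let $n\geq2k$ and
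$\epsilon n\leq\ell\leq k-\epsilon n$. If $\FF,\GG\subset\binom{[n]}k$ are cross
$\ell$-avoiding, then $|\FF||\GG|\leq e^{-cn}\binom nk^2$.
\end{thm}

\noindent
Frankl and R\"odl used a density increment argument (see also \cite{DK}). Keevash and Long
\cite{KL} found a proof for one family from the Frankl--Wilson theorem and dependent random
choice. An SDP problem whose matrix is indexed by single sets is too weak here, but we will
see that pairs of sets suffice.

Let $\Gamma$ be a graph. We call a real function $y$ on the sets of at most four vertices
\emph{feasible} if
\begin{equation}\label{eq:feasible}
y(\emptyset)=1,\qquad y(S)=0\text{ if $S$ contains an edge},\qquad
\bigl(y(S\cup T)\bigr)_{|S|,|T|\leq2}\succeq0.
\end{equation}
These are the constraints of the second level of the Lasserre hierarchy \cite{Las,Laurent}.
By duality, bounds valid for all feasible $y$ correspond to sum-of-squares proofs of degree
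four. An independent set $U$ gives a feasible function, equal to $1$ on the subsets of $U$
and $0$ elsewhere. Hence our first result contains Theorem~\ref{thm:FR} for large $n$.

\begin{thm}\label{thm:uniform}
For every $\epsilon>0$ there are $c,C>0$ with the following property. Let $n\geq2k$ and
$\epsilon k\leq\ell\leq(1-\epsilon)k$. Let $\Omega_1,\Omega_2$ be copies of $\binom{[n]}k$,
and join $x\in\Omega_1$ to $x'\in\Omega_2$ when $|x\cap x'|=\ell$. Then every feasible
function $y$ of this bipartite graph satisfies
\[
\sum_{x\in\Omega_1}\sum_{x'\in\Omega_2}y(\{x,x'\})\leq Ce^{-ck}\binom nk^2 .
\]
\end{thm}

The strength of SDP for such problems has mostly been studied for codes. Let
$0<\gamma\leq\frac12$, and suppose that $d=(1-\gamma)n$ is an even integer. The Frankl--R\"odl
graph $\Gamma(n,d)$ has vertex set $\{0,1\}^n$, and two words are adjacent if their Hamming
distance is exactly $d$. Its independence number is $o(2^n)$ even for very small $\gamma$,
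whereas the first level of the hierarchy gives $(\frac12-o(1))2^n$ as $\gamma\to0$
\cite{KG}. Several strengthenings of the first level fail as well \cite{BCGM,GMPT}. For this
reason these graphs are the standard hard instances for SDP relaxations of vertex cover.

Kauers, O'Donnell, Tan, and Zhou \cite{KOTZ} obtained the bound $o(2^n)$ for fixed
$\gamma\leq\frac14$ by a sum-of-squares proof of degree $4\lceil\frac1{4\gamma}\rceil$. Their
method needs $\gamma\gg1/\log n$, and they raised the possibility that no constant degree
works when $\gamma$ is of order $\sqrt{(\log n)/n}$. Our second result shows that degree four
always works. Let $\las(\Gamma)$ be the maximum of $\sum_xy(\{x\})$ over all feasible $y$.

\begin{thm}\label{thm:code}
Let $0<\gamma\leq\frac12$, and let $d=(1-\gamma)n$ be an even integer. Then the following
hold:
\begin{enumerate}
\item $\las(\Gamma(n,d))\leq Ce^{-c\gamma^2n}2^n$, where $c,C>0$ are absolute constants.
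\item If $\gamma\to0$ and $\gamma\sqrt n\to\infty$, then both $\las(\Gamma(n,d))$ and the
independence number of $\Gamma(n,d)$ are of the form $e^{-(1+o(1))\gamma^2n/2}\,2^n$.
\end{enumerate}
\end{thm}

\noindent
If $\gamma\sqrt n$ is bounded, then the words of weight less than $d/2$ form an independent
set of size $\Omega(2^n)$. So the second level certifies the bound $o(2^n)$ whenever it is
true. The case $\gamma=\frac12$ of (i) is an exponential SDP bound for the orthogonality
graph.

We turn to exact results. For $0<p<1$, the product measure of $\FF\subset2^{[n]}$ is
\[
\mu_p(\FF):=\sum_{F\in\FF}p^{|F|}(1-p)^{n-|F|}.
\]
Our third result says that, as far as these measures are concerned, forbidding the size
$\ell$ is as restrictive as forbidding all of $0,1,\ldots,\ell$.

\begin{thm}\label{thm:transfer}
For every $\zeta\in(0,1)$ there is $\epsilon>0$ with the following property. Let
$\ell\leq\epsilon n$, and let $\FF,\GG\subset2^{[n]}$ be cross $\ell$-avoiding families whose
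members have at least $\zeta n$ elements. Then there are cross $t$-intersecting families
$\FF^*,\GG^*\subset2^{[n+t]}$ such that
\[
\mu_p(\FF^*)\geq\mu_p(\FF)\quad\text{and}\quad\mu_p(\GG^*)\geq\mu_p(\GG)
\qquad\text{for all }p\in[\zeta,1).
\]
Moreover, if $\FF=\GG$, then we can take $\FF^*=\GG^*$.
\end{thm}

Thus every measure bound for cross $t$-intersecting families that does not depend on $n$
passes to cross $\ell$-avoiding families. For instance, Wu and Feng \cite{WF} recently proved
the bound $(p_1p_2)^t$ for $p_1,p_2\leq\frac1{t+1}$, extending the case $t=2$, $p_1=p_2$
in \cite{TT}. From their theorem and the measure version of the complete intersection
theorem \cite{AK1998,Filmus}, we get the following.

\begin{cor}\label{cor}
Under the assumptions of Theorem~\ref{thm:transfer}, the following hold:
\begin{enumerate}
\item If $\zeta\leq p_1,p_2\leq\frac1{t+1}$, then $\mu_{p_1}(\FF)\mu_{p_2}(\GG)\leq(p_1p_2)^t$.
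\item If $\FF=\GG$ and $\zeta\leq p<\frac12$, then
$\mu_p(\FF)\leq\max_{r\geq0}\sum_{i\geq t+r}\binom{t+2r}ip^i(1-p)^{t+2r-i}$.
\end{enumerate}
\end{cor}

\noindent
Some condition on the sizes is necessary, since sets with fewer than $\ell$ elements can
always be added. With $\zeta=p/2$, the excluded sets have total measure at most $e^{-pn/8}$.
The closest earlier work is by Ellis, Keller, and Lifshitz \cite{EKL}. Using a regularity
method, they reduced the $\ell$-avoiding problem to the $t$-intersecting one for a $k$-uniform
family, where $\ell$ is fixed, $\zeta n\leq k\leq(\frac12-\zeta)n$, and $n$ is large.

Erd\H{o}s \cite{Erdos} asked for the maximum size of an $\ell$-avoiding family in $2^{[n]}$.
Let
\[
\cK(n,t):=\begin{cases}
\{F\subset[n]:|F|\geq\frac{n+t}2\}&\text{if $n+t$ is even},\\
\{F\subset[n]:|F\cap[n-1]|\geq\frac{n+t-1}2\}&\text{if $n+t$ is odd}.
\end{cases}
\]
This is the largest $t$-intersecting family \cite{Katona}. Frankl \cite{Frankl} for $\ell=1$,
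and Frankl and F\"uredi \cite{FF} for fixed $\ell$ and $n\geq n_0(\ell)$, showed that the best
one can do is to add the sets of size less than $\ell$ to $\cK(n,t)$. For $\ell$ proportional
to $n$, the bound $(2-\delta)^n$ conjectured by Erd\H{o}s was proved in \cite{FR}. Our last
result gives the exact answer for all $\ell$ up to a constant times $n$.

\begin{thm}\label{thm:erdos}
There is an absolute constant $C$ with the following property. Let $n\geq C\ell$, and let
$\FF\subset2^{[n]}$ be $\ell$-avoiding. Then
\[
|\FF|\leq|\cK(n,\ell+1)|+\sum_{i<\ell}\binom ni .
\]
Moreover, if equality holds, then $\FF=\cK(n,\ell+1)\cup\{F\subset[n]:|F|<\ell\}$ up to a
permutation of $[n]$.
\end{thm}

We prove Theorem~\ref{thm:uniform} in Section~\ref{sec2}, Theorem~\ref{thm:code} in
Section~\ref{sec3}, and Theorems~\ref{thm:transfer} and~\ref{thm:erdos} in
Section~\ref{sec4}. The last section is combinatorial and can be read on its own. Its
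constants depend on a theorem from \cite{KL}, and we have not computed them.

Finally, we explain what the proofs have in common. Suppose that $|F\cap G|=\ell-j$ with
$j\geq1$. If $F'$ is obtained from $F$ by trading $j$ elements of $F\setminus G$ for $j$
elements of $G\setminus F$, then $|F'\cap G|=\ell$. So the pairs with too small an
intersection must themselves avoid a \emph{small} distance $j$, which forces them to be
sparse. (A similar use of a pair with a prescribed difference appears in
\cite[Section~5]{KL}.) Where \cite{TT} gains information from the diagonal blocks of the first
level, we gain it from blocks indexed by these pairs. In Section~\ref{sec4}, sparseness takes
the form of a large upper shadow.

\section{The $k$-uniform setting}\label{sec2}
\subsection{Corresponding SDP problem}
Theorem~\ref{thm:uniform} bounds the optimal value of the following problem; see \cite{LPV}
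for such relaxations on general bipartite graphs.
\[
\begin{array}{lll}
\text{(P):}&\text{maximize}&\sum_{x\in\Omega_1}\sum_{x'\in\Omega_2}y(\{x,x'\})\\[2mm]
&\text{subject to}&\text{$y$ satisfies \eqref{eq:feasible}}.
\end{array}
\]
We write $I$ and $J$ for the identity and all-ones matrices, and
$X\bullet Y:=\tr(X^{\mathsf T}Y)$. If $y$ is feasible and $|S|\leq2$, then the principal minor
on $\emptyset$ and $S$ shows that $0\leq y(S)\leq1$. The second level enters only through the
next statement, which is Hoffman's bound applied to pairs. It holds for any graph $\Gamma$.

\begin{prop}\label{prop:pairs}
Let $y$ be feasible for $\Gamma$, and let $e_v$ $(v\in W)$ be a finite list of pairs of
vertices. Let $B$ be a symmetric matrix indexed by $W$, with row sums $1$ and all eigenvalues
at least $-\eta$, where $\eta>0$. Suppose that $e_v\cup e_w$ contains an edge of $\Gamma$
whenever $B_{v,w}\neq0$. Then $\sum_{v\in W}y(e_v)\leq\eta|W|$.
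\end{prop}

\begin{proof}
Let $Y=(y(e_v\cup e_w))_{v,w}$, $\bm b=(y(e_v))_v$, and $\sigma=\sum_vy(e_v)$. Then $\tr Y=\sigma$
and $B\bullet Y=0$. Taking the Schur complement of the entry $y(\emptyset)=1$ in
\eqref{eq:feasible}, we get $Y\succeq\bm b\bm b^{\mathsf T}$, and so $J\bullet Y\geq\sigma^2$.
Since $B+\eta I-J/|W|\succeq0$, it follows that
\[
0\leq(B+\eta I-J/|W|)\bullet Y\leq\eta\sigma-\sigma^2/|W|.\qedhere
\]
\end{proof}

\subsection{Preliminaries}\label{sec2.2}
We refer to \cite{BCN} for distance-regular graphs. Consider such a graph with adjacency
matrix $A$, valency $\kappa$, and intersection numbers $a_h,b_h,c_h$. Let $B_i$ be its
distance-$i$ matrix, normalized to have row sums $1$. By the three-term recurrence,
\begin{equation}\label{eq:roots}
B_j=\prod_{h=1}^j\frac{A-\theta_hI}{\kappa-\theta_h},
\end{equation}
where $\theta_1,\ldots,\theta_j$ are the eigenvalues of the symmetric tridiagonal matrix with
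diagonal entries $a_0,\ldots,a_{j-1}$ and off-diagonal entries $\sqrt{b_{h-1}c_h}$
$(1\leq h<j)$.

For a matrix $M$, let $\|M\|$ be the largest sum of the absolute values of the entries in a
row. This norm is submultiplicative, and $\|\sum_i\lambda_iB_i\|=\sum_i|\lambda_i|$. If $M$ is
a polynomial of degree at most $s$ in $B_1$, then $B_{i_0}M$ is a linear combination of the
$B_i$ with $|i-i_0|\leq s$.

In the Johnson graph $J(n,k)$, the distance between $x,x'\in\binom{[n]}k$ is $|x\setminus x'|$.
For $n\geq2k$, the eigenvalues of $I-B_1$ are
\[
\nu_a=\frac{a(n+1-a)}{k(n-k)}\qquad(0\leq a\leq k).
\]
The eigenvalue $\nu_0=0$ is simple, and $a/k\leq\nu_a\leq2a/k$ for all $a$.

\begin{lemma}\label{lem:johnson}
If $1\leq j\leq m/8$, then all eigenvalues of $B_j$ in $J(2m,m)$ are at least $-(16j/m)^j$.
\end{lemma}

\begin{proof}
Here $\kappa=m^2$, $a_h=2h(m-h)$, and $\sqrt{b_{h-1}c_h}=h(m-h+1)$. Hence $|\theta_h|\leq4jm$ in
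\eqref{eq:roots}. Every eigenvalue $\theta$ of $A$ is at least $-m$. If $\theta>4jm$, then the
corresponding eigenvalue of $B_j$ is positive. Otherwise each factor has absolute value at
most $8jm/(m^2-4jm)\leq16j/m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}
Let $y$ be feasible, and put $d=k-\ell$ and $N=\binom nk$. Let $X$ be the $N\times N$ matrix with
entries $y(\{x,x'\})$, where $x\in\Omega_1$ and $x'\in\Omega_2$. Let $\phi_i=B_i\bullet X/N\geq0$
be the average of these entries over the pairs at distance $i$ in $J(n,k)$. We first show that
\begin{equation}\label{eq:phi-k}
\phi_{d+j}\leq(16j/d)^j\qquad\text{for }1\leq j\leq\min\{\ell,d/8\}.
\end{equation}
Put $m=d+j$, and fix disjoint sets $E,Z\subset[n]$ with $|E|=\ell-j$ and $|Z|=2m$. For
$v\in W:=\binom Zm$, let $e_v$ consist of $E\cup v\in\Omega_1$ and $E\cup(Z\setminus v)\in\Omega_2$.
If $|v\setminus w|=j$, then $E\cup v$ and $E\cup(Z\setminus w)$ share exactly $\ell$ elements, so
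$e_v\cup e_w$ contains an edge. By Proposition~\ref{prop:pairs} and Lemma~\ref{lem:johnson},
the average of $y(e_v)$ is at most $(16j/m)^j$. Each pair at distance $m$ is equal to $e_v$
for exactly one triple $(E,Z,v)$, and \eqref{eq:phi-k} follows.

Next we construct a matrix that is supported on these distances and is close to $J/N$. Fix
$\delta>0$ sufficiently small in terms of $\epsilon$. By enlarging $C$, we may assume that $k$
is large in terms of $\delta$. Let
\[
s=\lceil\delta k\rceil,\qquad r=\lceil\delta^3k\rceil,\qquad D=\prod_{a=1}^r\frac{3k}a.
\]
Then $\log D\leq r\log(3ek/r)\leq\frac12\delta^{5/2}k$. Let $T_s$ be the Chebyshev polynomial,
and define
\[
P(\nu)=\frac{T_s(1+r/k-\nu)}{T_s(1+r/k)}\prod_{a=1}^r\Bigl(1-\frac\nu{\nu_a}\Bigr).
\]
(Polynomials of this shape were used in \cite{KLS}.) We have $P(0)=1$ and $P(\nu_a)=0$ for
$1\leq a\leq r$. For $a>r$ we have $1+r/k-\nu_a\in[-1,1]$, and the product has absolute value
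at most $D$ at $\nu=\nu_a$. Also $T_s(1+z)\geq\frac12(1+\sqrt{2z})^s\geq\frac12e^{s\sqrt z}$ for
$0\leq z\leq\frac14$. Thus
\[
|P(\nu_a)|\leq2De^{-\delta^{5/2}k}\leq\rho:=2e^{-\delta^{5/2}k/2}\qquad(1\leq a\leq k).
\]
The recurrence $T_{h+1}(z)=2zT_h(z)-T_{h-1}(z)$ gives $\|T_s(B_1+\frac rkI)\|\leq5^s$, and we have
$\|I-(I-B_1)/\nu_a\|\leq3k/a$. Therefore $\|P(I-B_1)\|\leq5^sD\leq(5e)^s$.

Now let $M=B_{d+3s}P(I-B_1)$. Since $\deg P\leq2s$, this is a linear combination of the
$B_{d+j}$ with $s\leq j\leq5s$. By the choice of $\delta$ we have $5s\leq\ell$ and
$80s/d\leq\frac1{50}$. So \eqref{eq:phi-k} yields
\[
M\bullet X\leq N\|M\|\,50^{-s}\leq Ne^{-s}.
\]
On the other hand, all eigenvalues of $M':=M-J/N$ lie in $[-\rho,\rho]$, and hence
$\bigl[\begin{smallmatrix}\rho I&M'\\M'&\rho I\end{smallmatrix}\bigr]\succeq0$. Take the inner
product with the principal submatrix of \eqref{eq:feasible} indexed by the $2N$ singletons,
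whose trace is at most $2N$. This gives $M'\bullet X\geq-\rho N$. Consequently,
\[
J\bullet X=N(M\bullet X-M'\bullet X)\leq(e^{-\delta k}+\rho)N^2,
\]
which is the required bound. \qed

\section{The code setting}\label{sec3}
\subsection{Preliminaries}
We apply the notation of Section~\ref{sec2.2} to the hypercube $H(n,2)$. The matrix
$L:=\frac n2(I-B_1)$ has eigenvalues $0,1,\ldots,n$. The eigenvalues $0$ and $n$ are simple, and
$B_i$ acts on the corresponding eigenvectors as $1$ and $(-1)^i$, respectively.

\begin{lemma}\label{lem:hamming}
If $j$ is even and $2\leq j\leq m/8$, then all eigenvalues of $B_j$ in $H(m,2)$ are at least
$-(8j/m)^{j/2}$.
\end{lemma}

\begin{proof}
Here $\kappa=m$, $a_h=0$, and $b_{h-1}c_h=h(m-h+1)$. So the $\theta_h$ in \eqref{eq:roots} come
in opposite pairs and satisfy $\theta_h^2\leq4jm$. An eigenvalue of $B_j$ is then a product of
$j/2$ factors $(\theta^2-\theta_h^2)/(m^2-\theta_h^2)$. It is positive if $\theta^2>4jm$.
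Otherwise each factor has absolute value at most $4jm/(m^2-4jm)\leq8j/m$.
\end{proof}

To reach the optimal exponent we replace $T_s$ with the discrete Chebyshev polynomials. For
$0\leq r\leq n-2$, let
\[
Q_r(z)=\sum_{a=0}^r(-1)^a\binom ra\binom{r+a}a\prod_{b=1}^a\frac{z-b}{n-1-b},\qquad
R_r=\prod_{a=1}^r\frac{n-1+a}{n-1-a}.
\]
In the notation of \cite[Section~9.5]{KLSw}, $Q_r(z)$ is the Hahn polynomial
$Q_r(z-1;0,0,n-2)$. The first two properties below are standard, and the third is the
Chu--Vandermonde identity.

\begin{fact}\label{fact:hahn}
\begin{enumerate}
\item $\sum_{z=1}^{n-1}Q_r(z)Q_{r'}(z)$ equals $\frac{n-1}{2r+1}R_r$ if $r=r'$, and $0$ otherwise.
\item $Q_r(n-z)=(-1)^rQ_r(z)$.
\item $Q_r(0)=R_r$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:poly}
Let $s$ be an integer with $\sqrt{8n}\leq s\leq n/4$. There is a polynomial $P$ of degree at most
$s$ such that $P(0)=1$, $P(n-z)=(-1)^sP(z)$, $\|P(L)\|\leq2\cdot6^s$, and
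\[
|P(z)|\leq e^{4-s^2/(2n)}\qquad(z=1,\ldots,n-1).
\]
\end{lemma}

\begin{proof}
Let $h=\lceil n/s\rceil$, so that $h\leq2n/s\leq s/4$. Let $Q=\sum_rR_r^{-1/2}Q_r$, where $r$ runs
over the $h$ values $s,s-2,\ldots,s-2h+2$. All these values exceed $s/2$. We show that
$P=Q/Q(0)$ has the required properties. The symmetry follows from Fact~\ref{fact:hahn}\,(ii).

By Fact~\ref{fact:hahn}\,(i), the square matrix with entries
$\bigl(\frac{2r+1}{(n-1)R_r}\bigr)^{1/2}Q_r(z)$, where $0\leq r\leq n-2$ and $1\leq z\leq n-1$, is
orthogonal. So for each $z\in[n-1]$, the sum of $Q_r(z)^2/R_r$ over our $h$ values is at most
$n/s\leq h$. By the Cauchy--Schwarz inequality, $|Q(z)|\leq h$. Since $\log\frac{1+z}{1-z}\geq2z$
for $0\leq z<1$, we have $R_r\geq e^{r^2/n}$, and so
\[
Q(0)=\sum_rR_r^{1/2}\geq he^{(s-2h)^2/(2n)}\geq he^{s^2/(2n)-4}.
\]
This proves the bound on $|P(z)|$.

For $b\leq n/2$ we have $\|L-bI\|=n-b$. Hence each product in the definition of $Q_r(L)$ has
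norm at most $\frac{n-1}{n-1-a}\leq2$, and $\|Q_r(L)\|\leq2\sum_a\binom ra2^{r+a}=2\cdot6^r$. As
$R_r\geq1$ and $Q(0)\geq h$, we get $\|P(L)\|\leq2\cdot6^s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:code}}
Let $y$ be feasible for $\Gamma(n,d)$, and put $\mu=2^{-n}\sum_xy(\{x\})$. Both parts of the
theorem come from the following estimate.

\begin{lemma}\label{lem:code}
Let $s,\tau$ be integers of the same parity with $0\leq s<\tau\leq\min\{\gamma n,n/32\}$. Then
\[
\mu\leq e^{4-s^2/(2n)}+\Bigl(2\cdot6^\tau\,(32\tau/n)^{(\tau-s)/2}\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write the right-hand side as $\rho+\sqrt\sigma$. Since $\mu\leq1$, we may assume that
$s\geq\sqrt{8n}$. Let $X=(y(\{x,x'\}))_{x,x'}$ and $\phi_i=2^{-n}B_i\bullet X\geq0$. We have
$X\succeq0$, $\tr X=2^n\mu$, and, by taking a Schur complement, $J\bullet X\geq4^n\mu^2$.

Let $j$ be even, with $\tau-s\leq j\leq\tau+s$ and $m:=d+j\leq n$. Note that
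$8j/m\leq32\tau/n\leq1$. Fix an $m$-dimensional subcube $W$. For $v\in W$ let $e_v=\{v,\bar v\}$,
where $\bar v$ is the antipode of $v$ in $W$. If $v,w\in W$ are at distance $j$, then $v$ and
$\bar w$ are at distance $d$. So Proposition~\ref{prop:pairs} applies with the matrix of
Lemma~\ref{lem:hamming}. Each pair at distance $m$ is antipodal in exactly one such subcube,
and averaging over $W$ gives
\begin{equation}\label{eq:phi-code}
\phi_{d+j}\leq(8j/m)^{j/2}\leq(32\tau/n)^{(\tau-s)/2}.
\end{equation}

Take $P$ from Lemma~\ref{lem:poly}, and let $M=B_{d+\tau}P(L)$. As a polynomial in $B_1$, the
matrix $P(L)$ is even or odd according to the parity of $s$. Since the hypercube is
bipartite, $M$ is a linear combination of the matrices $B_{d+j}$ with $j$ as above. By
\eqref{eq:phi-code}, we have $M\bullet X\leq2^n\sigma$.

On the eigenspaces of $L$ for $0$ and $n$, the matrix $M$ acts as $1$ and as
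$(-1)^{d+\tau+s}=1$. Its other eigenvalues are at least $-\rho$. Hence
$M\succeq2^{-n}J-\rho I$, and $M\bullet X\geq2^n(\mu^2-\rho\mu)$. We conclude that
$\mu^2\leq\rho\mu+\sigma$, which implies $\mu\leq\rho+\sqrt\sigma$.
\end{proof}

For (i), let $\delta=(6e)^{-4}/32$ and $\tau=\lfloor\delta\gamma n\rfloor$. If $\tau<8$, then
$\gamma n$ is bounded, and the claim holds for large $C$. Otherwise choose $s$ of the same
parity as $\tau$ with $\tau/4\leq s\leq\tau/2$. Since $6^\tau(32\delta)^{\tau/4}=e^{-\tau}$,
Lemma~\ref{lem:code} gives
\[
\mu\leq e^{4-\tau^2/(32n)}+\sqrt2\,e^{-\tau/2}\leq Ce^{-c\gamma^2n}.
\]

For (ii), let $\tau=\gamma n$, and let $\tau-s$ be the least even integer that is at least
$6\tau/\log\frac1{32\gamma}$. Then $s=(1-o(1))\gamma n$, and
$6^\tau(32\gamma)^{(\tau-s)/2}\leq6^\tau e^{-3\tau}\leq e^{-\tau}$. Hence
\[
\mu\leq e^{4-s^2/(2n)}+\sqrt2\,e^{-\gamma n/2}=e^{-(1+o(1))\gamma^2n/2}.
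\]
Conversely, the words of weight less than $(1-\gamma)n/2$ form an independent set. By the
standard estimate for moderate deviations of the binomial distribution, its density is
$e^{-(1+o(1))\gamma^2n/2}$. Since the independence number is at most $\las(\Gamma(n,d))$, this
proves (ii). \qed

\section{The measure setting}\label{sec4}
\subsection{Preliminaries}
For $\cB\subset2^{[n]}$, let $\cB^\uparrow$ be the family of all supersets of members of $\cB$,
and let
\[
\nabla^j\cB:=\{A\cup U:A\in\cB,\ U\subset[n]\setminus A,\ |U|=j\}.
\]
We need two known results. The first is the case of length $2j$ and distance $j$ of a theorem
of Keevash and Long \cite[Theorem~3]{KL}.

\begin{fact}\label{fact:KL}
There is an absolute constant $\delta>0$ such that the following holds for all $q\geq3$ and
$j\geq1$. A subset of $[q]^{2j}$ with no two words at Hamming distance $j$ has size at most
$q^{(2-\delta)j}$.
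\end{fact}

The second is Pl\"unnecke's inequality for commutative graphs \cite{Pl}; see also \cite{Pe}.

\begin{fact}\label{fact:Pl}
Let $\cB\subset\binom{[n]}k$ be non-empty, and let $D_i$ be the minimum of
$|\nabla^i\cB'|/|\cB'|$ over all non-empty $\cB'\subset\cB$. Then $D_j^2\geq D_{2j}$.
\end{fact}

\noindent
Indeed, the inclusion graph with layers $\cB,\nabla^1\cB,\nabla^2\cB,\ldots$ is commutative.
A path $A\subset A\cup\{a\}\subset A\cup\{a,b\}$ can be rerouted through $A\cup\{b\}$, and the new
middle vertices are distinct for distinct paths that share their first edge or their last edge.

The next lemma is the main step of this section.

\begin{lemma}\label{lem:expand}
For all $\zeta\in(0,1)$ and $\Lambda>1$ there is $\epsilon>0$ with the following property. Let
$1\leq j\leq\ell\leq\epsilon n$ and $\cB\subset\binom{[n]}k$. Suppose that for each $A\in\cB$ there
is a set $G_A\subset[n]$ such that
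\[
|G_A|\geq\zeta n,\qquad|A\cap G_A|=\ell-j,\qquad|A'\cap G_A|\neq\ell\ \text{ for all }A'\in\cB.
\]
Then $|\nabla^j\cB|\geq\Lambda^j|\cB|$.
\end{lemma}

\begin{proof}
Choose an integer $q\geq3$ with $q^\delta\zeta^2/4\geq\Lambda^2$, where $\delta$ is from
Fact~\ref{fact:KL}. Then choose $\epsilon\in(0,\frac1{3q})$ with
$(\zeta-3\epsilon)(1-3q\epsilon)^q\geq\zeta/2$.

Take a uniformly random sequence of $2jq$ distinct elements of $[n]$, and cut it into blocks
$Z_1,\ldots,Z_{2j}$ of size $q$. Let $Z$ be their union. We identify the sets $U\subset Z$ that
have one element in each block with the words in $[q]^{2j}$. Call a pair $(A,U)$
\emph{admissible} if $A\in\cB$, $U$ is such a set, $U\subset G_A\setminus A$, and
$Z\cap A\cap G_A=\emptyset$. We count admissible pairs in two ways.

Suppose that $(A,U)$ and $(A',U')$ are admissible and $A\cup U=A'\cup U'$. Then $A'$ is obtained
from $A$ by removing $U'\setminus U$ and adding $U\setminus U'$. The removed elements lie in
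$A\cap Z$, so they are not in $G_A$. The added elements are in $G_A$. Therefore
\[
|A'\cap G_A|=\ell-j+|U\setminus U'|,
\]
and the words $U$ and $U'$ are not at distance $j$. By Fact~\ref{fact:KL}, each member of
$\nabla^{2j}\cB$ is the union of at most $q^{(2-\delta)j}$ admissible pairs.

On the other hand, fix $A\in\cB$ and one position in each block. Reveal the elements in these
$2j$ positions first, and then the rest of the sequence. Given the previous elements, each of
the first $2j$ lies in $G_A\setminus A$ with probability at least
$(\zeta n-\ell-2j)/n\geq\zeta-3\epsilon$. Each later one avoids $A\cap G_A$ with probability at
least $(n-\ell-2jq)/n\geq1-3q\epsilon$. So the expected number of admissible pairs is at least
$q^{2j}(\zeta/2)^{2j}|\cB|$.

Comparing the two counts, we get
$|\nabla^{2j}\cB|\geq(q^\delta\zeta^2/4)^j|\cB|\geq\Lambda^{2j}|\cB|$. The assumption of the lemma
passes to all subfamilies of $\cB$, so $D_{2j}\geq\Lambda^{2j}$. The lemma now follows from
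Fact~\ref{fact:Pl}.
\end{proof}

We use the lemma as follows. Let $\FF,\GG$ be cross $\ell$-avoiding families whose members have
at least $\zeta n$ elements. Then $\FF$ is partitioned into
\begin{equation}\label{eq:partition}
\begin{aligned}
\FF_0&:=\{F\in\FF:|F\cap G|\geq t\text{ for all }G\in\GG\},\\
\FF_j&:=\{F\in\FF\setminus\FF_0:\textstyle\min_{G\in\GG}|F\cap G|=\ell-j\}\qquad(1\leq j\leq\ell).
\end{aligned}
\end{equation}
For $j\geq1$, each member of $\nabla^j\FF_j$ meets some $G\in\GG$ in at most $\ell$ elements. Hence
\begin{equation}\label{eq:private}
\nabla^j\FF_j\cap\FF_0^\uparrow=\emptyset .
\end{equation}
If $\ell\leq\epsilon n$, then Lemma~\ref{lem:expand} applies to $\FF_j\cap\binom{[n]}k$ for each
$k$. Summing over $k$, we obtain, for all $0<p<1$,
\begin{equation}\label{eq:expand}
\mu_p(\nabla^j\FF_j)\geq\Bigl(\frac{\Lambda p}{1-p}\Bigr)^j\mu_p(\FF_j).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:transfer}}
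Take $\epsilon$ from Lemma~\ref{lem:expand} with $\Lambda=2\zeta^{-3}$. Define $\FF_j$ by
\eqref{eq:partition}, and define $\GG_j$ by exchanging the roles of the two families. Put
$E_0=\emptyset$ and $E_j=\{n+1,\ldots,n+j+1\}$ for $1\leq j\leq\ell$. Let $\FF^*$ consist of the
subsets of $[n+t]$ that contain $F\cup E_j$ for some $j\geq0$ and $F\in\FF_j$. Define $\GG^*$ in
the same way. If $\FF=\GG$, then $\FF^*=\GG^*$.

Let $F\in\FF_i$ and $G\in\GG_j$. If $i=0$ or $j=0$, then $|F\cap G|\geq t$. Otherwise
$|F\cap G|\geq\ell-\min\{i,j\}$ and $|E_i\cap E_j|=\min\{i,j\}+1$. Thus $\FF^*$ and $\GG^*$ are
cross $t$-intersecting.

Let $\zeta\leq p<1$ and $1\leq j\leq\ell$. The family $\FF^*$ contains all $S\subset[n+t]$ with
$S\cap[n]\in\FF_0^\uparrow$, and all $S\supset E_j$ with $S\cap[n]\in\nabla^j\FF_j$. By
\eqref{eq:private} and \eqref{eq:expand},
\[
\mu_p(\FF^*)-\mu_p(\FF_0)\geq p^{j+1}\mu_p(\nabla^j\FF_j)
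\geq\zeta^{2j}(\Lambda\zeta)^j\mu_p(\FF_j)=2^j\mu_p(\FF_j).
\]
Dividing by $2^j$ and summing over $j$, we get
$\sum_{j\geq1}\mu_p(\FF_j)\leq\mu_p(\FF^*)-\mu_p(\FF_0)$, that is, $\mu_p(\FF)\leq\mu_p(\FF^*)$. The
same argument applies to $\GG$. \qed

\subsection{Proof of Theorem~\ref{thm:erdos}}
The bound now depends on $n$, so we cannot add new points. We use two consequences of
classical results instead. Let $K(s)=|\cK(n,s)|$ for $s\geq1$, let $K(0)=2^n$, and write
$K=K(t)$.

\begin{fact}\label{fact:classical}
\begin{enumerate}
\item {\rm(Katona \cite{Katona})} An $s$-intersecting family in $2^{[n]}$ has size at most
$K(s)$. For $s\geq2$, equality holds only for the copies of $\cK(n,s)$.
\item {\rm(Katona \cite{Katona})} If $\cA\subset\binom{[n]}k$ is $t$-intersecting and $k\geq t$,
then at least $\frac k{k-t+1}|\cA|$ sets of size $k-t+1$ are contained in members of $\cA$.
\item {\rm(Harper \cite{Harper})} Among the subfamilies of $2^{[n]}$ of a given size, the
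$r$-neighbourhood in the Hamming metric is smallest for some family that consists of all sets
of size less than $u$ and some sets of size $u$, for a suitable $u$.
\item {\rm(Pyber \cite{Pyber})} If $n\geq2u$ and $\cA,\cA'\subset\binom{[n]}u$ are cross
$1$-intersecting, then $|\cA||\cA'|\leq\binom{n-1}{u-1}^2$.
\end{enumerate}
\end{fact}

Let $V(i)=\sum_{h\leq i}\binom nh$ for integers $i$, and extend $V$ linearly between consecutive
integers. For integers $i\geq(n+1)/3$ we have $\binom ni\leq2\binom n{i-1}$, and so
$V(i)\leq3V(i-1)$. For $s\geq2$ we have
$V(\lfloor\frac{n-s}2\rfloor)\leq K(s)$ and $K(s-1)\leq V(\lfloor\frac{n-s}2\rfloor+1)$, while
$K(0)=2K(1)$. Hence
\begin{equation}\label{eq:ratio}
K(s-1)\leq3K(s)\qquad(1\leq s\leq n/10).
\end{equation}

\begin{lemma}\label{lem:harper}
Let $2\leq t\leq n/10$, and let $\cU,\cH\subset2^{[n]}$ be cross $t$-intersecting. If
$|\cU|=K-\Delta$ with $0\leq\Delta\leq K/2$, then $|\cH|\leq K+79\Delta$.
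\end{lemma}

\begin{proof}
The family $\cH$ is disjoint from the $(t-1)$-neighbourhood of the family of complements of
the members of $\cU$. We bound the size of this neighbourhood by
Fact~\ref{fact:classical}\,(iii). Let $a=(n-t)/2$. If $n+t$ is even, then $K=V(a)$. If $n+t$ is
odd, put $u=a+\frac12$ and $\beta=\binom{n-1}{u-1}$. Then $K=V(u-1)+\beta$, and
$V(a)-K=\frac{t-1}{n-t+1}\beta\leq\beta/2$.

First suppose that $n+t$ is odd and $\Delta\leq\beta/2$. Harper's family then consists of the
sets of size less than $u$ and a family $\cA\subset\binom{[n]}u$ of size $\beta-\Delta$. Note that
$u+t-1=n-u$. A set outside the neighbourhood either has more than $n-u$ elements, or is the
complement of a $u$-element set meeting all members of $\cA$. By
Fact~\ref{fact:classical}\,(iv),
\[
|\cH|\leq V(u-1)+\beta^2/(\beta-\Delta)\leq K+2\Delta .
\]

In the remaining cases, $K\leq V(a)\leq K+\Delta$. Write $|\cU|=V(a-\theta)$ with
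$0\leq\theta\leq a$. Passing to the upper shadow does not decrease the density in a layer, so the
neighbourhood has size at least $V(a-\theta+t-1)$. Hence
\[
|\cH|\leq2^n-V(a-\theta+t-1)=V(a+\theta).
\]
Let $g(i)=\binom ni/V(i)$, which is decreasing in $i$. On an interval $(i-1,i)$, the derivative
of $\log V$ is at least $g(i)$, and it is at most $3g(i)$ if $i\geq a$. So this derivative at any
point to the right of $a$ is at most three times its value at any point to the left of $a$.
It follows that $V(a+\theta)/V(a)\leq(V(a)/V(a-\theta))^3$, and
\[
|\cH|\leq(K+\Delta)^4/(K-\Delta)^3\leq K+79\Delta .
\]
In the last step we used the convexity of $(1+z)^4/(1-z)^3$ on $[0,\frac12]$.
\end{proof}

\begin{lemma}\label{lem:layer}
Let $2\leq t\leq n$ and $b=\lceil\frac{n+t}2\rceil$. If $\cU\subset2^{[n]}$ is $t$-intersecting,
then at most $n(K-|\cU|)$ sets of size $b$ are missing from $\cU$.
\end{lemma}

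\begin{proof}
We follow Katona's proof of Fact~\ref{fact:classical}\,(i). Let $u_k$ be the number of
$k$-element sets in $\cU$, and let $m_k=\binom nk-u_k$. Then $u_k=0$ for $k<t$. If $A\in\cU$ has
size $k$, then the complement of a $(k-t+1)$-element subset of $A$ is not in $\cU$. By
Fact~\ref{fact:classical}\,(ii),
\[
u_k\leq\tfrac{k-t+1}k\,m_{n+t-1-k}\leq\bigl(1-\tfrac1n\bigr)m_{n+t-1-k}\qquad(k\geq t).
\]
Use this for $t\leq k\leq n+t-1-b$. If $n+t$ is odd, then the layer $k=b-1=n+t-1-k$ remains, and
there the first inequality gives $u_k\leq\binom{n-1}k$. Summing over all layers, we get
$|\cU|\leq K-\frac1n\sum_{i\geq b}m_i$.
\end{proof}

We now prove the theorem. Take $\epsilon$ from Lemma~\ref{lem:expand} with $\zeta=\frac14$ and
$\Lambda=1000$. Choose $C$ so large that $n\geq C\ell$ implies $\ell\leq\epsilon n$, $t\leq n/10$, and
\begin{equation}\label{eq:small}
\sum_{k<n/4}\binom nk\leq\frac1{4n}\binom nb,\qquad\text{where }b=\Bigl\lceil\frac{n+t}2\Bigr\rceil.
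\end{equation}
Let
\[
\cL=\{F\in\FF:|F|\geq n/4\},\qquad\cS=\{F\in\FF:\ell\leq|F|<n/4\}.
\]
Suppose that $|\cL|+|\cS|\geq K$. It suffices to show that $\cS=\emptyset$ and that $\cL$ is a
copy of $\cK(n,t)$.

The family $\cL$ is cross $\ell$-avoiding with itself. Partition it into $\cL_0,\ldots,\cL_\ell$ as
in \eqref{eq:partition}, and let $\cU=\cL_0^\uparrow$. This family is $t$-intersecting, so
\[
0\leq\Delta:=K-|\cU|\leq\Delta_0:=K-|\cL_0|.
\]
By \eqref{eq:expand} with $p=\frac12$, we have $|\cL_j|\leq1000^{-j}|\nabla^j\cL_j|$ for $j\geq1$.
We use this twice.

First, $\nabla^j\cL_j$ is $(t-j-1)$-intersecting, so its size is at most $3^{j+1}K$ by
\eqref{eq:ratio}. Hence $\sum_{j\geq1}|\cL_j|\leq K/4$. Also $|\cS|\leq K/4$ by \eqref{eq:small}.
Therefore $\Delta\leq\Delta_0\leq K/2$.

Second, $\cU$ and $\cL^\uparrow$ are cross $t$-intersecting, and now Lemma~\ref{lem:harper} gives
$|\cL^\uparrow\setminus\cU|\leq80\Delta$. By \eqref{eq:private}, we have
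$\nabla^j\cL_j\subset\cL^\uparrow\setminus\cU$ for $j\geq1$. Thus
\begin{equation}\label{eq:bad}
\sum_{j\geq1}|\cL_j|\leq80\Delta\sum_{j\geq1}1000^{-j}\leq\Delta_0/4 .
\end{equation}

It remains to bound $|\cS|$ in terms of $\Delta_0$. Let $m$ be the number of $b$-element sets not
in $\FF$. By Lemma~\ref{lem:layer}, we have $m\leq n\Delta+|\cU\setminus\cL_0|\leq n\Delta_0$. For
$\ell\leq k<n/4$, join a $k$-element set to a $b$-element set if they share exactly $\ell$
elements. This bipartite graph is biregular with positive degrees, and no edge has both ends in
$\FF$. So the density of $\FF$ in $\binom{[n]}k$ is at most $m/\binom nb$. By \eqref{eq:small},
\begin{equation}\label{eq:S}
|\cS|\leq m/(4n)\leq\Delta_0/4 .
\end{equation}

From \eqref{eq:bad} and \eqref{eq:S} we obtain $K\leq|\cL|+|\cS|\leq K-\Delta_0/2$. Hence
$\Delta_0=0$, and then $\cS=\emptyset$ and $\cL=\cL_0$. So $\cL$ is a $t$-intersecting family of
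size $K$, and Fact~\ref{fact:classical}\,(i) shows that it is a copy of $\cK(n,t)$. \qed

\end{document}
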